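\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
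\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title[Tilts of forms and the Kato--Kuzumaki conjecture]
{Tilts of forms and the Kato--Kuzumaki conjecture for $p$-adic fields away from $p$: with an application to the period-index problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification\/}: 11D88, 11E76, 14G20, 14G45, 16K50}
\keywords{Perfectoid tower, tilting, forms over $p$-adic fields, zero-cycles, Lazard ring, period-index problem.}

\begin{abstract}
To find zeros of forms over a $p$-adic field, we carry the forms along a perfectoid tower to a Noetherian layer of its tilt.
Our main result says that for a prime $\ell\neq p$, forms of degrees $d_1,\ldots,d_r$ in more than $\sum_j\ell^{2\ord_\ell(d_j)}$ variables have a common zero in an extension of degree prime to $\ell$. This bound is optimal.
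It gives the property $C_2^0$ conjectured by Kato and Kuzumaki up to a power of $p$, and hence proves their conjecture in every degree prime to $p$.
We deduce period-index bounds, away from $p$, for function fields of $p$-adic varieties of any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tilting turns problems in mixed characteristic into problems in characteristic $p$, but the rings on which it operates are far from Noetherian.
Ishiro, Nakazato and Shimomoto \cite{INS} developed a way to use it without leaving finite level.
One approaches a perfectoid ring by a \textit{perfectoid tower}
$$
R_0\to R_1\to R_2\to\cdots
$$
of Noetherian rings, each of which has a Noetherian tilt $R_i^{s.\flat}$.
If the transition maps have $p$-power degree, then for a prime $\ell\neq p$ an $\ell$-primary question on $R_0$ can be moved up the tower and answered on a layer of the tilt.
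This was applied in \cite{INS} to \'etale cohomology and to divisor class groups; see \cite{Hay} for other invariants.
Here we study a Diophantine problem, and a tower of this kind appears in our reduction to characteristic $p$.

Let $K$ be a finite extension of $\mathbb{Q}_p$ with residue field $k$.
A field is called $C_i$ if every form of degree $d$ in more than $d^i$ variables has a non-trivial zero in it.
Lang proved that $k(\!(t)\!)$ is $C_2$ (\cite{La52}), and E.~Artin expected the same of $K$.
Ax and Kochen confirmed this for $\mathbb{Q}_p$ when $p$ is large in terms of $d$ (\cite{AxK}).
However, Terjanian found a counterexample (\cite{Te66}), and in fact $\mathbb{Q}_p$ is not $C_i$ for any $i$ (\cite{ArK}).
In 1986, Kato and Kuzumaki proposed to repair Artin's conjecture by using zero-cycles in place of points.
The \textit{index} $\ind(X)$ of a variety $X$ is the greatest common divisor of the degrees of its closed points.

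\begin{conjecture}[Kato--Kuzumaki \cite{KK86}]
The field $K$ has the property $C_2^0$. That is, every hypersurface $X\subseteq\PP^n_K$ of degree $d$ with $d^2\leq n$ has index $1$.
\end{conjecture}

This is one of three properties $C_0^2$, $C_1^1$, $C_2^0$ that they predicted for $K$.\footnote{They stated their conjectures for arbitrary fields. In that generality there are counterexamples; see for instance \cite{CTM}.}
The first is proved in \cite{KK86}, and the second is a theorem of Wittenberg (\cite{Wi15}).
For the third, Kato and Kuzumaki treated hypersurfaces of prime degree.
Heath-Brown proved that $r$ quadratic forms in more than $4r$ variables have a common zero if $k$ is large in terms of $r$ (\cite{HB10}), and so they always have one in an extension of odd degree.
As far as we know, the conjecture has remained open for general composite degrees, even up to a power of $p$.
We prove the following.

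\begin{maintheorem}[see Theorem \ref{zeros} and Example \ref{sharp}]\label{mt1}
Let $\ell\neq p$ be a prime, and let $f_1,\ldots,f_r\in K[x_0,\ldots,x_n]$ be forms of degrees $d_1,\ldots,d_r$. If
$$
\ell^{2\ord_\ell(d_1)}+\cdots+\ell^{2\ord_\ell(d_r)}\leq n,
$$
then $f_1,\ldots,f_r$ have a common non-trivial zero in a finite extension of $K$ of degree prime to $\ell$.
The bound is optimal for every $K$, $\ell$ and $d_1,\ldots,d_r$.
\end{maintheorem}

Two obstacles stand in the way of deducing this from characteristic $p$.

One is that tilting is not additive, so that a form over $K$ has no tilt.
Following Scholze (\cite{Sch12}), we approximate it instead.
For each precision $N$, we attach to a form $f$ of degree $d$ a polynomial on some layer $R_i^{s.\flat}$, whose approximate zeros give approximate zeros of $f$ (Proposition \ref{tiltform}).
The passage through the tower changes the degrees of points only by powers of $p$ (Lemma \ref{descend}).

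The other obstacle is that this polynomial, when regarded as a form over $k[t]$, has degree $dp^i$, where $i$ grows with $N$.
Lang's theorem is therefore of no use.
What we need is a version of it in which only the $\ell$-part of the degree appears, and this is Theorem \ref{charp}.
Since the tilted forms are defined over $k[t]$, we can work on a smooth projective variety over $k$ and compute its Chern numbers in the Lazard ring.
If there is no approximate zero, then certain of these numbers lie in the ideal $(\ell,v_1)$.
The generator $\ell$ comes from the finite field $k$, and the generator $v_1$ from the parameter $t$.
Modulo this ideal the universal formal group law has height $2$, which explains the exponent in Main Theorem \ref{mt1}.

Main Theorem \ref{mt1} implies that Artin's conjecture is true for the fixed field of an $\ell$-Sylow subgroup of $\Gal(\overline{K}/K)$.
This property passes to function fields.

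\begin{maintheorem}[Theorem \ref{KK}]\label{mt2}
Let $F$ be a finitely generated extension of $K$ of transcendence degree $m\geq0$, and let $X\subseteq\PP^n_F$ be a hypersurface of degree $d$ with $d^{m+2}\leq n$.
Then $\ind(X)$ is a power of $p$ dividing $d$.
In particular, the conjecture of Kato and Kuzumaki holds for all hypersurfaces over $K$ of degree prime to $p$.
\end{maintheorem}

We do not prove the conjecture in full. Our method gives no information on the $p$-part of the index when $p$ divides $d$ (Remark \ref{atp}).

Our last result concerns Brauer classes $\alpha$ of period prime to $p$ over such a field $F$.
Saltman proved that $\ind(\alpha)$ divides $\per(\alpha)^2$ if $m=1$ (\cite{Sa97}).
Antieau, Auel, Ingalls, Krashen and Lieblich obtained the exponent $4$ for $m=2$ and periods prime to $6p$ (\cite{AAIKL}).
For $2$-primary classes, bounds for all $m$ follow from Leep's work on quadratic forms (\cite{Le13}).
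We know of no earlier bound for odd periods and $m\geq3$.

\begin{maintheorem}[Theorem \ref{periodindex}]\label{mt3}
Let $F$ be as in Main Theorem \ref{mt2}, and let $\ell\neq p$ be a prime.
For every $\ell$-primary class $\alpha\in\Br(F)$, the index $\ind(\alpha)$ divides $\per(\alpha)^{\ell^{m+1}-1}$.
\end{maintheorem}

Let us indicate the origins of the other ideas that we use.
Esnault, Levine and Wittenberg studied the index by means of cobordism and Gabber's alterations, over Henselian fields with algebraically closed residue field (\cite{ELW}); one may view their setting as the case of height $1$.
Proposition \ref{height} was suggested by the theorems of Conner--Floyd and tom Dieck, which bound the cobordism class of a manifold on which an abelian $\ell$-group acts without fixed points (\cite{CF64}, \cite{tD70}; see \cite{Ha19} for algebraic fixed point theorems of this kind).
The passage to function fields follows Leep, and Main Theorem \ref{mt3} rests on Matzri's bound for $C_i$ fields (\cite{Ma16}).
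Kartas has already used tilting to study forms (\cite{Ka25}).
He showed that for each $d$ there is a finite totally ramified extension of $\mathbb{Q}_p$ such that Artin's conjecture in degree $d$ holds over all untilts of $\mathbb{F}_p(\!(t^{1/p^\infty})\!)$ containing it.
That statement does not control the degree of the extension, which is the issue here.

The plan of the paper is the following.
In \S\ref{SectCharp}, we find approximate zeros of forms over $k[t]$.
In \S\ref{SectTower}, we set up the perfectoid tower and tilt forms along it.
In \S\ref{SectAppl}, we combine the two and prove the Main Theorems.
The Appendix states the classical results on the Lazard ring that are needed in \S\ref{SectCharp}.

\medskip
\textbf{Convention}:
\begin{itemize}
\item
$p$ and $\ell$ are distinct primes, $k$ is a finite field of characteristic $p$, and $\ord_\ell$ is the $\ell$-adic valuation.
\item
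A \textit{form} is a homogeneous polynomial of a specified positive degree. It may be zero.
\item
The valuation ring of a valued field $E$ is written $\cO_E$. A vector in $\cO_E^{n+1}$ is \textit{primitive} if one of its coordinates is a unit.
\item
$\LL\subseteq\mathbb{Z}[\mathbf{b}]$ is the Lazard ring. The series $\exp(u)$, $\Phi(u,v)$, $[d](u)$ and the elements $v_1,v_2\in\LL$ are defined in \S\ref{Appendix}.
\end{itemize}

\section{Forms in positive characteristic}\label{SectCharp}

The goal of this section is Theorem \ref{charp}.
In \S\ref{numbers}, we attach elements of $\LL$ to line bundles and give a criterion for them to be divisible by $\ell$.
In \S\ref{fibers}, we carry out the computation that produces the ideal $(\ell,v_1)$.
In \S\ref{approxzeros}, we apply it to an alteration of $\PP^1_k\times\PP^n_k$.

\subsection{Characteristic numbers of line bundles}\label{numbers}

\begin{definition}
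Let $Y$ be a smooth projective scheme over a field, and put $\CH(Y)[\mathbf{b}]:=\CH^*(Y)\otimes\mathbb{Z}[\mathbf{b}]$.
\begin{enumerate}
\item
For a line bundle $M$ on $Y$, we put $c(M):=\exp(c_1(M))$, a nilpotent element of $\CH(Y)[\mathbf{b}]$.
For a divisor $D$, we put $c(D):=c(\cO_Y(D))$.
\item
We let $\cC(Y)\subseteq\CH(Y)[\mathbf{b}]$ be the $\LL$-subalgebra generated by all the $c(M)$.
\item
For $\varphi\in\CH(Y)[\mathbf{b}]$, we put
$$
\int_Y\varphi:=\deg\bigl(\varphi\cdot P(T_Y)^{-1}\bigr)\in\mathbb{Z}[\mathbf{b}].
$$
Here $P$ is the multiplicative class defined in \S\ref{Appendix}, and $\deg$ is the degree, over the ground field, of the zero-dimensional component.
\end{enumerate}
\end{definition}

\begin{lemma}\label{basic}
For a smooth projective scheme $Y$ over a field, we have the following.
\begin{enumerate}
\item
$c(M\otimes M')=\Phi(c(M),c(M'))$ and $c(M^{\otimes d})=[d](c(M))$ for $d\in\mathbb{Z}$.
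\item
If $D\subseteq Y$ is a smooth divisor, then $\int_Yc(D)\varphi=\int_D\varphi|_D$ for all $\varphi$.
\item
$\int_Y\varphi\in\LL$ for all $\varphi\in\cC(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): This is the additivity of $c_1$ together with the definition of $\Phi$.

(2): We have $c(D)=c_1(\cO_Y(D))P(\cO_Y(D))$ and $P(T_Y)|_D=P(T_D)P(\cO_Y(D))|_D$. Now apply the projection formula.

(3): Degrees do not change under extension of the ground field, so we may take it to be algebraically closed.
Every line bundle is a quotient of two very ample ones.
By (1), we may thus assume that $\varphi=c(M_1)\cdots c(M_s)$ with each $M_i$ very ample.
By Bertini's theorem and (2), we get $\int_Y\varphi=\int_W1$ for a smooth projective (possibly empty) scheme $W$.
This lies in $\LL$ by Theorem \ref{Merkurjev}.
\end{proof}

In the next lemma it matters that the divisibility takes place in $\LL$, and not only in $\mathbb{Z}[\mathbf{b}]$.

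\begin{lemma}\label{divisible}
Let $Y$ be a smooth projective $k$-scheme.
Let $E_0,\ldots,E_r$ be effective divisors, all supported on one strict normal crossings divisor.
Assume that $E_0\cap\cdots\cap E_r$ has no closed point of degree prime to $\ell$ over $k$. Then
$$
\int_Yc(E_0)\cdots c(E_r)\,\varphi\in\ell\LL\qquad\text{for all }\varphi\in\cC(Y).
$$
\end{lemma}

\begin{proof}
Let $\{D_i\}$ be the irreducible components of the strict normal crossings divisor, and put $D_J:=\bigcap_{i\in J}D_i$ for a set $J$ of indices.
By Lemma \ref{basic} (1), $c(E_j)$ lies in the ideal of $\cC(Y)$ generated by the $c(D_i)$ with $D_i\subseteq E_j$.
So $c(E_0)\cdots c(E_r)$ lies in the ideal generated by the products $\prod_{i\in J}c(D_i)$, where $J$ runs over sets with $D_J\subseteq E_0\cap\cdots\cap E_r$.
By repeated use of Lemma \ref{basic} (2), it is enough to show that $\int_W\cC(W)\subseteq\ell\LL$ for each connected component $W$ of such a $D_J$.

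The scheme $W$ is smooth, projective and geometrically irreducible over the finite field $k_W:=H^0(W,\cO_W)$.
By the Lang--Weil estimate (\cite{LW54}), it has a point over every extension of $k_W$ of sufficiently large degree, and in particular over one of degree prime to $\ell$.
Our assumption then forces $\ell$ to divide $[k_W:k]$.
The integral over $W$ as a $k$-scheme is $[k_W:k]$ times the integral over $W$ as a $k_W$-scheme.
The latter takes values in $\LL$ on $\cC(W)$ by Lemma \ref{basic} (3).
\end{proof}

\subsection{Divisors that are partly divisible by $\ell$}\label{fibers}

\begin{proposition}\label{height}
Let $Y$ be a smooth projective $k$-scheme, let $A$ and $B$ be divisors on $Y$, and put $\Delta:=\ell A+B$.
Let $\alpha\in\cC(Y)$, and assume the two conditions below.
\begin{itemize}
\item[(a)]
$c(\Delta)c(A)=0$.
\item[(b)]
$\int_Yc(B)\alpha\varphi\in\ell\LL$ for all $\varphi\in\cC(Y)$.
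\end{itemize}
Then $\int_Yc(\Delta)\alpha$ belongs to the ideal $(\ell,v_1)$ of $\LL$.
\end{proposition}

\begin{proof}
Put $\xi:=c(A)$. For $s\geq0$, let $\lambda_s\in\LL/\ell\LL$ be the class of $\int_Y\xi^s\alpha$.
As $\xi$ is nilpotent, $\lambda_s=0$ for large $s$.
By Theorem \ref{Lazard}, we can write
$$
[\ell](u)=\sum_{s\geq\ell}a_su^s\quad\text{in }(\LL/\ell\LL)[\![u]\!],\qquad a_\ell=v_1\neq0.
$$
Since $\ell A=\Delta-B$, Lemma \ref{basic} (1) gives
$$
[\ell](\xi)=\Phi\bigl(c(\Delta),[-1](c(B))\bigr)\equiv c(\Delta)\mod c(B)\cC(Y).
$$
We multiply this by $\xi^j\alpha$ and integrate. In view of (b), the result is
\begin{equation}\label{recursion}
\sum_{s\geq\ell}a_s\lambda_{s+j}=\int_Yc(\Delta)\xi^j\alpha\quad\text{in }\LL/\ell\LL\qquad(j\geq0).
\end{equation}
By (a), the right-hand side is zero when $j\geq1$.

We claim that $\lambda_s=0$ for all $s>\ell$.
If not, let $s_0>\ell$ be the largest index with $\lambda_{s_0}\neq0$.
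For $j=s_0-\ell$, the equality (\ref{recursion}) reads $v_1\lambda_{s_0}=0$.
This is impossible because $\LL/\ell\LL$ is a domain, and the claim is proved.
For $j=0$, the equality (\ref{recursion}) now says that $\int_Yc(\Delta)\alpha=v_1\lambda_\ell$ in $\LL/\ell\LL$.
\end{proof}

\subsection{Approximate zeros}\label{approxzeros}

We use Gabber's theorem in the following form. The extension of the ground field that appears in the general statement is separable here, since $k$ is perfect.

\begin{theorem}[Gabber; {\cite[Theorem 2.1]{IT14}}]\label{Gabber}
Let $V$ be an integral projective $k$-scheme, and let $Z\subsetneq V$ be a closed subset.
Then there are a connected smooth projective $k$-scheme $Y$ and a surjective, generically finite morphism $Y\to V$ of degree prime to $\ell$, such that the preimage of $Z$ is the support of a strict normal crossings divisor.
\end{theorem}

\begin{construction}\label{model}
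Let $g_1,\ldots,g_r\in k[t][x_0,\ldots,x_n]$ be non-zero forms of degrees $d_1,\ldots,d_r$ in the variables $x_i$, and fix an integer $M\geq1$.
Put $Q:=\PP^1_k\times\PP^n_k$, where $t$ is the coordinate on $\PP^1_k$.
The closure $\Gamma_j\subseteq Q$ of the divisor $\{g_j=0\}\subseteq\mathbb{A}^1_k\times\PP^n_k$ is a divisor of bidegree $(e_j,d_j)$ for some $e_j\geq0$.
Let $\cJ\subseteq\cO_Q$ be the ideal that is trivial outside $\{t=0\}$ and is generated on $\mathbb{A}^1_k\times\{x_i\neq0\}$ by
$$
t^M,\ g_1/x_i^{d_1},\ \ldots,\ g_r/x_i^{d_r}.
$$
We apply Theorem \ref{Gabber} to the blow-up of $Q$ along $\cJ$ and to the preimage of $\{t=0\}\cup\Gamma_1\cup\cdots\cup\Gamma_r$.
This gives a morphism $\pi:Y\to Q$ of degree $\delta$ prime to $\ell$, together with the following effective divisors on $Y$.
All of them are supported on one strict normal crossings divisor.
\begin{itemize}
\item
$\Delta:=\pi^*\{t=0\}$. We write $\Delta=\ell A+B$, where $B$ is the part of $\Delta$ made of the components whose multiplicity is prime to $\ell$.
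\item
$\Theta$ is defined by $\cJ\cO_Y=\cO_Y(-\Theta)$. Its support lies in $\Delta$.
\item
$T_j:=\pi^*\Gamma_j-\Theta$ for $j=1,\ldots,r$. It is effective because $\cJ$ contains the ideal of $\Gamma_j$.
\end{itemize}
\end{construction}

\begin{proposition}\label{point}
In Construction \ref{model}, assume that $\nu:=\sum_j\ell^{2\ord_\ell(d_j)}$ is at most $n$.
Then $B\cap T_1\cap\cdots\cap T_r$ has a closed point of degree prime to $\ell$ over $k$.
\end{proposition}

\begin{proof}
Suppose that it has none. Let $H$ be the pullback of $\cO_{\PP^n}(1)$ to $Y$, and put
$$
h:=c(H),\qquad\varepsilon:=c(\Delta),\qquad\alpha:=h^{n-\nu}c(T_1)\cdots c(T_r).
$$
The line bundle $\cO_Y(\Delta)$ comes from $\PP^1_k$, so it is trivial on each component of $\Delta$. It follows that
\begin{equation}\label{vertical}
\varepsilon\,c(D)=0\quad\text{for every divisor $D$ supported on $\Delta$.}
\end{equation}
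Thus the condition (a) of Proposition \ref{height} is satisfied.
The condition (b) holds by Lemma \ref{divisible}. Therefore
\begin{equation}\label{inideal}
\int_Y\varepsilon\alpha\in(\ell,v_1).
\end{equation}

We now compute this integral directly.
We have $\cO_Y(T_j)\cong H^{\otimes d_j}\otimes\cO_Y(e_j\Delta-\Theta)$.
By (\ref{vertical}) and Lemma \ref{basic} (1), this gives $\varepsilon\,c(T_j)=\varepsilon\,[d_j](h)$.
Writing $\prod_j[d_j](u)=\sum_sq_su^s$ with $q_s\in\LL$, we obtain
$$
\int_Y\varepsilon\alpha=\sum_sq_s\int_Y\varepsilon h^{n-\nu+s}.
$$
The terms with $s>\nu$ vanish, since $c_1(H)^{n+1}=0$.
The terms with $s<\nu$ lie in $(\ell,v_1)$, by Corollary \ref{dseries} and Lemma \ref{basic} (3).
Finally, $\varepsilon h^n=c_1(\cO_Y(\Delta))c_1(H)^n$ is a zero-cycle of degree $\delta$, so the term with $s=\nu$ is $q_\nu\delta$.
By Corollary \ref{dseries} we have $q_\nu\notin(\ell,v_1)$, and $\delta$ is prime to $\ell$.
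This contradicts (\ref{inideal}).
\end{proof}

\begin{theorem}\label{charp}
Let $g_1,\ldots,g_r\in k[t][x_0,\ldots,x_n]$ be forms of degrees $d_1,\ldots,d_r$ such that $\sum_j\ell^{2\ord_\ell(d_j)}\leq n$, and let $M\geq1$.
Then there are a finite extension $E$ of $k(\!(t)\!)$ of degree prime to $\ell$ and a primitive vector $y\in\cO_E^{n+1}$ with $g_j(y)\in t^M\cO_E$ for all $j$.
\end{theorem}

\begin{proof}
We may discard the forms that are zero, and so we can use Construction \ref{model}.
Let $z\in B\cap T_1\cap\cdots\cap T_r$ be a closed point given by Proposition \ref{point}, and let $\kappa$ be its residue field.
Choose $i$ such that $x_i\neq0$ at $\pi(z)$.
Since $z\in T_j$, the function $g_j/x_i^{d_j}$ lies in $\mathfrak{m}_z\cJ\cO_{Y,z}$.
By Nakayama's lemma, $\cJ\cO_{Y,z}$ is generated by $t^M$. Hence
\begin{equation}\label{small}
g_j/x_i^{d_j}\in t^M\cO_{Y,z}\qquad(j=1,\ldots,r).
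\end{equation}

Since $z\in B$, there is an isomorphism of $k$-algebras $\widehat{\cO}_{Y,z}\cong\kappa[\![z_0,\ldots,z_n]\!]$ under which $t$ is a unit times $z_0^{m_0}\cdots z_n^{m_n}$, with $m_0$ prime to $\ell$.
Map this ring to $\kappa[\![\tau]\!]$ by sending $z_0$ to $\tau$ and each of $z_1,\ldots,z_n$ to $\tau^\ell$.
The image of $t$ has order $e:=m_0+\ell(m_1+\cdots+m_n)$.
So $E:=\kappa(\!(\tau)\!)$ is an extension of $k(\!(t)\!)$ of degree $e[\kappa:k]$, which is prime to $\ell$.
Let $y$ be a primitive vector representing the composite $\Spec\cO_E\to Y\to\PP^n_k$.
By (\ref{small}), it has the required property.
\end{proof}

\section{A perfectoid tower and tilts of forms}\label{SectTower}

We now connect forms over a $p$-adic field with forms over $k[t]$.
In \S\ref{tower}, we describe the tower and its tilt, and compare their finite extensions.
In \S\ref{tiltingforms}, we approximate a form on a layer of the tilt.

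\subsection{The tower and its small tilts}\label{tower}

Let $K$ be a finite extension of $\mathbb{Q}_p$ with residue field $k$ and uniformizer $\varpi$.
Let $C$ be the completion of an algebraic closure $\overline{K}$, and let $C^\flat$ be its tilt.
There is a multiplicative map $C^\flat\to C$, $a\mapsto a^\sharp$, and the absolute value on $C^\flat$ is given by $|a|=|a^\sharp|$.
For a vector $y$, we define $y^\sharp$ coordinatewise.
Fix compatible roots $\varpi^{1/p^i}$. They define an element $t\in C^\flat$ with $t^\sharp=\varpi$, and $C^\flat$ is a completed algebraic closure of $k(\!(t)\!)$.

\begin{construction}\label{Rtower}
For $i\geq0$, put $K_i:=K(\varpi^{1/p^i})$, and let $R_i$ be the $\varpi$-adic completion of $\cO_{K_i}[x_0^{1/p^i},\ldots,x_n^{1/p^i}]$. Then
$$
R_i/\varpi R_i\cong k[t^{1/p^i},x_0^{1/p^i},\ldots,x_n^{1/p^i}]/(t).
$$
The $p$-th power map sends $R_{i+1}/\varpi R_{i+1}$ onto $R_i/\varpi R_i$, with kernel generated by $\varpi^{1/p}$.
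Moreover, each $R_i$ is $\varpi$-adically complete and $\varpi$-torsion free.
So $\{R_i\}_{i\geq0}$ is a perfectoid tower arising from $(R_0,(\varpi))$ in the sense of \cite[\S3.3]{INS}.
Its $i$-th small tilt is the inverse limit of the rings $R_{i+j}/\varpi R_{i+j}$ $(j\geq0)$ along the $p$-th power maps. Explicitly,
$$
R_i^{s.\flat}=\text{the $t$-adic completion of }k[t^{1/p^i},x_0^{1/p^i},\ldots,x_n^{1/p^i}].
$$
We write $S$ for the $t$-adic completion of $\bigcup_iR_i^{s.\flat}$.
It is a perfect ring, namely the tilt of the completed union of the $R_i$ (cf.\ \cite[\S3.5]{INS}).

Omitting the variables, we get the tower $\{\cO_{K_i}\}_{i\geq0}$ with small tilts $k[\![t^{1/p^i}]\!]$.
The completion $K_\infty$ of $\bigcup_iK_i$ is a perfectoid field, and $K_\infty^\flat$ is the completed perfect closure of $k(\!(t)\!)$.
\end{construction}

The next lemma, like the trace argument in \cite[\S4.1]{INS}, uses that the transition maps have $p$-power degree.

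\begin{lemma}\label{descend}
Let $E\subseteq C^\flat$ be a finite extension of $k(\!(t)\!)$ of degree prime to $\ell$. Let $y\in\cO_E^{n+1}$ and $N\geq1$.
Then there are a finite extension $K'\subseteq C$ of $K$ of degree prime to $\ell$ and a vector $x\in\cO_{K'}^{n+1}$ with $x\equiv y^\sharp\bmod\varpi^N\cO_C$.
\end{lemma}

\begin{proof}
The degree $e$ of $EK_\infty^\flat$ over $K_\infty^\flat$ is the separable degree of $E$ over $k(\!(t)\!)$, so it is prime to $\ell$.
By the tilting equivalence for finite extensions (\cite[Theorem 3.7]{Sch12}), we have $EK_\infty^\flat=L^\flat$ for an extension $L\subseteq C$ of $K_\infty$ of degree $e$.
In particular, $y^\sharp\in\cO_L^{n+1}$.
By Krasner's lemma, $L=K_\infty(\gamma)$ for an element $\gamma$ whose minimal polynomial over $K_\infty$ has coefficients in some $K_{i_0}$.
For $i\geq i_0$, the field $K_i(\gamma)$ has degree $ep^i$ over $K$, and the union of these fields is dense in $L$.
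We can therefore take $K'=K_i(\gamma)$ with $i$ large.
\end{proof}

\subsection{Approximation on a Noetherian layer}\label{tiltingforms}

Every element of the Witt ring of a perfect $\mathbb{F}_p$-algebra has a unique expansion $a=\sum_{m\geq0}p^m[a_m]$. We call the $a_m$ its \textit{coordinates}.
Fontaine's ring map $\theta:W(\cO_{C^\flat})\to\cO_C$ sends $a$ to $\sum_mp^ma_m^\sharp$, and it maps $W(\cO_{K_\infty^\flat})$ onto $\cO_{K_\infty}$.
For $a\in W(\cO_{C^\flat})$, put $\|a\|:=\sup_m|a_m|$.
If $c\in\cO_{C^\flat}$ is non-zero, then $\|a\|\leq|c|$ holds exactly when $[c]$ divides $a$. Consequently,
\begin{equation}\label{Gauss}
\|a+b\|\leq\max(\|a\|,\|b\|),\qquad\|ab\|\leq\|a\|\,\|b\|,\qquad|\theta(a)|\leq\|a\|.
\end{equation}

The following is a variant of Scholze's approximation lemma \cite[Lemma 6.5]{Sch12}.
We prove it with the division algorithm of Kedlaya and Liu \cite[\S3.3]{KL15}.

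\begin{proposition}\label{tiltform}
Let $f\in\cO_K[x_0,\ldots,x_n]$ be a form of degree $d$, and let $N\geq1$.
For every sufficiently large $i$, there is a form $g\in k[t][x_0,\ldots,x_n]$ of degree $dp^i$ such that for all $y\in\cO_{C^\flat}^{n+1}$,
$$
|g(y)|\leq|t|^{Np^i}\quad\Longrightarrow\quad|f(y^\sharp)|\leq|\varpi|^N.
$$
\end{proposition}

\begin{proof}
Let $S_d\subseteq S$ be the set of elements that involve only monomials of total degree $d$ in $x_0,\ldots,x_n$.
Let $W_d\subseteq W(S)$ be the set of elements all of whose coordinates lie in $S_d$.
By the homogeneity of the universal polynomials for Witt addition and multiplication, $W_d$ is a $W(\cO_{K_\infty^\flat})$-submodule.
Evaluation at $y\in\cO_{C^\flat}^{n+1}$ is a ring map $S\to\cO_{C^\flat}$. It induces a ring map $W(S)\to W(\cO_{C^\flat})$, which we write as $w\mapsto w(y)$.

Write $f=\sum_Ic_Ix^I$. Choose $\widetilde{c}_I$ and $\eta$ in $W(\cO_{K_\infty^\flat})$ with $\theta(\widetilde{c}_I)=c_I$ and $\theta(\eta)=p/\varpi$.
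We define elements $w_s\in W_d$ for $s\geq0$, starting with $w_0:=\sum_I\widetilde{c}_I[x^I]$.
Given $w_s$, we write
$$
w_s=[G_s]+pw_s'\quad(G_s\in S_d,\ w_s'\in W_d),\qquad\text{and put}\quad w_{s+1}:=[G_s]+[t]\eta w_s'.
$$
Since $\theta([t]\eta)=p$, we have $\theta(w_s(y))=f(y^\sharp)$ for all $s$ and $y$. We claim that
\begin{equation}\label{estimate}
\|w_s(y)\|\leq\gamma_s:=\max(|G_s(y)|,|t|^s).
\end{equation}
This is clear for $s=0$. Assume it for $s$.
Then $\|w_{s+1}(y)-[G_s(y)]\|\leq|t|\gamma_s$ by (\ref{Gauss}), and in particular $|G_{s+1}(y)-G_s(y)|\leq|t|\gamma_s$.
If $|G_s(y)|>|t|\gamma_s$, we get $\|w_{s+1}(y)\|\leq|G_s(y)|=|G_{s+1}(y)|$.
Otherwise $\gamma_s=|t|^s$, and we get $\|w_{s+1}(y)\|\leq|t|^{s+1}$.
This proves (\ref{estimate}).

Modulo $t^N$, the element $G_N$ is a finite sum of monomials.
So for all large $i$ there is a polynomial
$$
G\in k[t^{1/p^i},x_0^{1/p^i},\ldots,x_n^{1/p^i}]\subseteq R_i^{s.\flat}
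$$
with $G\in S_d$ and $G\equiv G_N\bmod t^NS$.
Then $g:=G^{p^i}$ is a form of degree $dp^i$ over $k[t]$.
If $|g(y)|\leq|t|^{Np^i}$, then $|G_N(y)|\leq|t|^N$.
By (\ref{Gauss}) and (\ref{estimate}), we conclude that $|f(y^\sharp)|\leq\|w_N(y)\|\leq|t|^N=|\varpi|^N$.
\end{proof}

\section{Applications to $p$-adic fields and their function fields}\label{SectAppl}

In \S\ref{padic}, we deduce Main Theorem \ref{mt1} from the results of \S\ref{SectCharp} and \S\ref{SectTower}.
In \S\ref{functionfields}, we derive Main Theorems \ref{mt2} and \ref{mt3}.

For a field $F$ of characteristic $0$, let $F^{(\ell)}$ denote the fixed field of an $\ell$-Sylow subgroup of $\Gal(\overline{F}/F)$.
Its finite subextensions have degree prime to $\ell$ over $F$.
Conversely, since the Sylow subgroups are conjugate, every finite extension of $F$ of degree prime to $\ell$ has an $F$-embedding into $F^{(\ell)}$.

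\subsection{Zeros of forms over $p$-adic fields}\label{padic}

The approximate zeros that we construct lie in extensions of unbounded degree, so a compactness argument is not available.
We use the following generalization of Greenberg's theorem instead.

\begin{theorem}[Moret-Bailly; {\cite[Theorem 1.2]{MB12}}]\label{MB}
Let $R$ be a Henselian valuation ring whose fraction field has characteristic $0$, and let $V$ be an $R$-scheme of finite presentation.
If $V(R/aR)\neq\emptyset$ for every non-zero $a\in R$, then $V(R)\neq\emptyset$.
\end{theorem}

\begin{theorem}\label{zeros}
Let $K$ be a finite extension of $\mathbb{Q}_p$.
Let $f_1,\ldots,f_r\in K[x_0,\ldots,x_n]$ be forms of degrees $d_1,\ldots,d_r$ such that $\sum_j\ell^{2\ord_\ell(d_j)}\leq n$.
Then they have a common non-trivial zero in a finite extension of $K$ of degree prime to $\ell$.
\end{theorem}

\begin{proof}
After scaling, the $f_j$ have coefficients in $\cO_K$. Put $\Omega:=K^{(\ell)}$, and fix $N\geq1$.
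We apply Proposition \ref{tiltform} to each $f_j$, with the same large $i$, and obtain forms $g_j$ of degrees $d_jp^i$ over $k[t]$.
Since $\ord_\ell(d_jp^i)=\ord_\ell(d_j)$, Theorem \ref{charp} applies to them with $M=Np^i$.
It yields an extension $E$ of $k(\!(t)\!)$ of degree prime to $\ell$, which we embed in $C^\flat$, and a primitive vector $y\in\cO_E^{n+1}$ with $|g_j(y)|\leq|t|^{Np^i}$ for all $j$.
Then $y^\sharp$ is primitive, and $|f_j(y^\sharp)|\leq|\varpi|^N$ for all $j$.

Take $K'$ and $x$ as in Lemma \ref{descend}, and embed $K'$ in $\Omega$ over $K$.
We obtain a primitive vector $x\in\cO_\Omega^{n+1}$ such that
$$
f_1(x)\equiv\cdots\equiv f_r(x)\equiv0\mod\varpi^N\cO_\Omega.
$$

Now let $N$ vary. One of the coordinates, say $x_0$, is a unit for infinitely many $N$.
Hence the system $f_j(1,x_1,\ldots,x_n)=0$ $(j=1,\ldots,r)$ is solvable modulo every non-zero element of the Henselian valuation ring $\cO_\Omega$.
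By Theorem \ref{MB}, it has a solution in $\cO_\Omega$.
This solution is defined over a finite subextension of $\Omega/K$, whose degree is prime to $\ell$.
\end{proof}

\begin{example}\label{sharp}
Let $d_1,\ldots,d_r$ be arbitrary, and put $a_j:=\ord_\ell(d_j)$.
Choose a central division algebra $D_j$ of degree $\ell^{a_j}$ over $K$.
Let $f_j$ be the $(d_j/\ell^{a_j})$-th power of its reduced norm, regarded as a form of degree $d_j$ on $D_1\oplus\cdots\oplus D_r$.
Each $D_j$ remains a division algebra over every extension of degree prime to $\ell$.
So these forms, in $\sum_j\ell^{2a_j}$ variables, have no common non-trivial zero in such an extension.
Thus the bound in Theorem \ref{zeros} cannot be lowered.
\end{example}

\subsection{Zero-cycles and the period-index problem}\label{functionfields}

In this subsection, $F$ is a finitely generated extension of transcendence degree $m$ of a finite extension $K$ of $\mathbb{Q}_p$.

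\begin{corollary}\label{Sylow}
The field $F^{(\ell)}$ is $C_{m+2}$.
\end{corollary}

\begin{proof}
The image of $\Gal(\overline{F}/F^{(\ell)})$ in $\Gal(\overline{K}/K)$ is a pro-$\ell$ group, so it lies in an $\ell$-Sylow subgroup.
We may therefore choose $K^{(\ell)}$ inside $F^{(\ell)}$.

Consider a form over $K^{(\ell)}$ of degree $d$ in more than $d^2$ variables.
It is defined over a finite subextension $K'$, and $\Gal(\overline{K}/K^{(\ell)})$ is also an $\ell$-Sylow subgroup of $\Gal(\overline{K}/K')$.
Since $\ell^{2\ord_\ell(d)}\leq d^2$, Theorem \ref{zeros} for $K'$ gives a non-trivial zero in $K^{(\ell)}$.
So $K^{(\ell)}$ is $C_2$.

By the theorem of Lang and Nagata (\cite{La52}, \cite{Na57}), an extension of transcendence degree $m$ of a $C_2$ field is $C_{m+2}$. This applies to $F^{(\ell)}/K^{(\ell)}$.
\end{proof}

\begin{theorem}\label{KK}
Let $X\subseteq\PP^n_F$ be a hypersurface of degree $d$ with $d^{m+2}\leq n$.
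Then $\ind(X)$ is a power of $p$ dividing $d$. If $d$ is prime to $p$, then $X$ has a zero-cycle of degree $1$.
\end{theorem}

\begin{proof}
Intersecting $X$ with a line shows that $\ind(X)$ divides $d$.
For each prime $\ell\neq p$, Corollary \ref{Sylow} gives a point of $X$ over $F^{(\ell)}$, and hence a closed point of degree prime to $\ell$.
\end{proof}

For the period-index problem, we need the following result.

\begin{theorem}[Matzri \cite{Ma16}]\label{Matzri}
Let $L$ be a $C_i$ field $(i\geq1)$ that contains a primitive $\ell$-th root of unity.
Then every element of $\Br(L)$ of order $\ell$ is a sum of at most $\ell^{i-1}-1$ classes of symbol algebras of degree $\ell$.
\end{theorem}

\begin{theorem}\label{periodindex}
Put $e:=\ell^{m+1}-1$. If $\alpha\in\Br(F)$ is killed by $\ell^s$, then $\ind(\alpha)$ divides $\ell^{se}$.
\end{theorem}

\begin{proof}
Assume first that $s=1$.
All finite extensions of $F^{(\ell)}$ have $\ell$-power degree, so $F^{(\ell)}$ contains the $\ell$-th roots of unity.
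By Corollary \ref{Sylow} and Theorem \ref{Matzri}, the index of $\alpha$ over $F^{(\ell)}$ divides $\ell^e$.
The index of an $\ell$-primary class does not change in extensions of degree prime to $\ell$. Hence $\ind(\alpha)$ divides $\ell^e$.

For $s>1$ we use induction, for all $F$ at once.
By the first case, $\ell^{s-1}\alpha$ is split by an extension $F'/F$ of degree dividing $\ell^e$.
Then $\alpha_{F'}$ is killed by $\ell^{s-1}$, so its index divides $\ell^{(s-1)e}$.
It remains to note that $\ind(\alpha)$ divides $[F':F]\ind(\alpha_{F'})$.
\end{proof}

\begin{remark}\label{atp}
The assumption $\ell\neq p$ was used in an essential way twice.
The tower multiplies the degrees of forms and of points by powers of $p$, and Theorem \ref{Gabber} is not available for $\ell=p$.
We do not know whether Theorem \ref{zeros} holds for $\ell=p$.
This is all that is missing for the property $C_2^0$ of $p$-adic fields.
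\end{remark}

\section{Appendix: The Lazard ring and Chern numbers}\label{Appendix}

Nothing in this appendix is new. We state the two theorems used in \S\ref{SectCharp} and record one consequence.

Put $\mathbb{Z}[\mathbf{b}]:=\mathbb{Z}[b_1,b_2,\ldots]$ and $\exp(u):=u+b_1u^2+b_2u^3+\cdots$.
Let $\log(u)$ be the inverse of $\exp(u)$ under composition. Define
$$
\Phi(u,v):=\exp(\log u+\log v),\qquad[d](u):=\exp(d\log u)\quad(d\in\mathbb{Z}).
$$
Then $\Phi$ is a formal group law.
The subring $\LL\subseteq\mathbb{Z}[\mathbf{b}]$ generated by its coefficients is the \textit{Lazard ring}, over which $\Phi$ is the universal formal group law.
The series $[d](u)=du+\cdots$ has coefficients in $\LL$.
Let $v_s\in\LL$ be the coefficient of $u^{\ell^s}$ in $[\ell](u)$.

\begin{theorem}[Lazard; see {\cite[Appendix A2]{Ra86}}]\label{Lazard}
Put $I_1:=(\ell)$ and $I_2:=(\ell,v_1)$, as ideals of $\LL$. For $s=1,2$, we have the following.
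\begin{enumerate}
\item
$\LL/I_s$ is a polynomial ring over $\mathbb{F}_\ell$, in which $v_s$ is non-zero.
\item
Modulo $I_s$, the lowest term of $[\ell](u)$ is $v_su^{\ell^s}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{dseries}
For positive integers $d_1,\ldots,d_r$, the image of $[d_1](u)\cdots[d_r](u)$ in $(\LL/I_2)[\![u]\!]$ has order exactly $\sum_j\ell^{2\ord_\ell(d_j)}$.
\end{corollary}

\begin{proof}
Over the domain $\LL/I_2$, the orders of power series without constant term add under multiplication and multiply under composition.
We have $[dd'](u)=[d]([d'](u))$. The series $[\ell](u)$ has order $\ell^2$, and $[d](u)$ has order $1$ if $d$ is prime to $\ell$.
\end{proof}

Let $P$ be the multiplicative characteristic class of vector bundles whose value on a line bundle $M$ is
$$
P(M)=1+b_1c_1(M)+b_2c_1(M)^2+\cdots.
$$
Over the complex numbers, the next theorem is due to Milnor and Quillen. We need it in characteristic $p$.

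\begin{theorem}[Merkurjev; {\cite[Theorem 8.2]{Me02}}]\label{Merkurjev}
For every smooth projective variety $W$ over a field, the polynomial $\deg\bigl(P(T_W)^{-1}\bigr)\in\mathbb{Z}[\mathbf{b}]$ belongs to $\LL$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{AAIKL}
B. Antieau, A. Auel, C. Ingalls, D. Krashen and M. Lieblich, \emph{Period-index bounds for arithmetic threefolds}, Invent. Math. \textbf{216} (2019), 301--335.

\bibitem{ArK}
G. I. Arkhipov and A. A. Karatsuba, \emph{Local representation of zero by a form}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 948--961.

\bibitem{AxK}
J. Ax and S. Kochen, \emph{Diophantine problems over local fields I}, Amer. J. Math. \textbf{87} (1965), 605--630.

\bibitem{CTM}
J.-L. Colliot-Th\'el\`ene and D. Madore, \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu \textbf{3} (2004), 1--16.

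\bibitem{CF64}
P. E. Conner and E. E. Floyd, \emph{Differentiable periodic maps}, Springer (1964).

\bibitem{tD70}
T. tom Dieck, \emph{Actions of finite abelian $p$-groups without stationary points}, Topology \textbf{9} (1970), 359--366.

\bibitem{ELW}
H. Esnault, M. Levine and O. Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015), 693--718.

\bibitem{Ha19}
O. Haution, \emph{Fixed point theorems involving numerical invariants}, Compos. Math. \textbf{155} (2019), 260--288.

\bibitem{Hay}
K. Hayashi, \emph{Structural properties and tilting correspondences of perfectoid towers}, arXiv:2605.27283.

\bibitem{HB10}
D. R. Heath-Brown, \emph{Zeros of systems of $\mathfrak{p}$-adic quadratic forms}, Compos. Math. \textbf{146} (2010), 271--287.

\bibitem{IT14}
L. Illusie and M. Temkin, \emph{Expos\'e X. Gabber's modification theorem (log smooth case)}, in: Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents, Ast\'erisque \textbf{363--364} (2014).

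\bibitem{INS}
S. Ishiro, K. Nakazato and K. Shimomoto, \emph{Perfectoid towers and their tilts: with an application to the \'etale cohomology groups of local log-regular rings}, Algebra Number Theory \textbf{19} (2025), 2307--2358.

\bibitem{Ka25}
K. Kartas, \emph{Perfectoid $C_i$ transfer}, preprint (2025).

\bibitem{KK86}
K. Kato and T. Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory \textbf{24} (1986), 229--244.

\bibitem{KL15}
K. S. Kedlaya and R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque \textbf{371} (2015).

\bibitem{La52}
S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. \textbf{55} (1952), 373--390.

\bibitem{LW54}
S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem{Le13}
D. B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. Reine Angew. Math. \textbf{679} (2013), 65--73.

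\bibitem{Ma16}
E. Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. \textbf{368} (2016), 413--427.

\bibitem{Me02}
A. Merkurjev, \emph{Algebraic oriented cohomology theories}, in: Algebraic number theory and algebraic geometry, Contemp. Math. \textbf{300} (2002), 171--193.

\bibitem{MB12}
L. Moret-Bailly, \emph{An extension of Greenberg's theorem to general valuation rings}, Manuscripta Math. \textbf{139} (2012), 153--166.

\bibitem{Na57}
M. Nagata, \emph{Note on a paper of Lang concerning quasi algebraic closure}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. \textbf{30} (1957), 237--241.

\bibitem{Ra86}
D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press (1986).

\bibitem{Sa97}
D. J. Saltman, \emph{Division algebras over $p$-adic curves}, J. Ramanujan Math. Soc. \textbf{12} (1997), 25--47; correction, ibid. \textbf{13} (1998), 125--129.

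\bibitem{Sch12}
P. Scholze, \emph{Perfectoid spaces}, Publ. Math. I.H.\'E.S. \textbf{116} (2012), 245--313.

\bibitem{Te66}
G. Terjanian, \emph{Un contre-exemple \`a une conjecture d'Artin}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{262} (1966), A612.

\bibitem{Wi15}
O. Wittenberg, \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}, Duke Math. J. \textbf{164} (2015), 2185--2211.

\end{thebibliography}
\end{document}
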